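\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\UH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\subs}{\subseteq}
\newcommand{\minus}{\smallsetminus}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{fact}[prop]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\title{Existential closedness on the upper half-plane}
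\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The existential closedness problem for the modular $j$-function asks for minimal geometric conditions under which an algebraic variety must meet the graph of $j$. Aslanyan recently solved it for the extension of $j$ to $\C\minus\R$, and showed that the conjectured answer is false on the upper half-plane. Here the problem is solved on the upper half-plane: the broadness of each subsystem has to be measured over the field generated by the other arguments of $j$. With this change the conjecture is true, and no weaker condition which is invariant under M\"obius transformations of the arguments will do. The same is proved when only some of the arguments are confined to the upper half-plane. The proof finds a suitable real boundary point by the maximum principle, and there applies the density argument from Kirby's work on blurred exponentiation.
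\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existential closedness problem for the modular function $j$ on the upper half-plane $\UH$. The problem is to find minimal geometric conditions under which a variety $V\subs\C^n\times\C^n$ must contain points
\[(z,j(z))=(z_1,\ldots,z_n,j(z_1),\ldots,j(z_n)).\]
See the introductions to \cite{Ete} and \cite{EZ}.

Throughout, $V$ is closed and irreducible and $n\ge1$. Its coordinate functions are the \emph{inputs} $x_1,\ldots,x_n$ and the \emph{outputs} $y_1,\ldots,y_n$, regarded as elements of $\C(V)$. For $K\subs[n]=\{1,\ldots,n\}$ we write $x_K$ for $(x_k)_{k\in K}$. We write $\td(a/b)$ for the transcendence degree of $\C(a,b)$ over $\C(b)$, and $\td(a)$ when $b$ is empty.

\begin{defn}
$V$ is \emph{broad} if $\td(x_K,y_K)\ge|K|$ for all $K\subs[n]$. It is \emph{input-free} if no input is constant and there is no relation $x_k=gx_l$ with $k\ne l$ and $g\in\PGL_2(\Q)$. It is \emph{free} if in addition no output is constant and no modular polynomial vanishes on a pair of outputs.
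\end{defn}

\begin{conj}[Aslanyan--Kirby, {\cite[Conjecture~1.2]{AK}}]\label{AK conj}
If $V$ is broad and free and meets $\UH^n\times\C^n$, then $(z,j(z))\in V$ for some $z\in\UH^n$.
\end{conj}

Eterovi\'c and Herrero \cite{EH} proved this when the inputs are algebraically independent, and Gallinaro \cite{Gal} proved it for products $X\times W$ with $X$ defined by real M\"obius relations. Recently Aslanyan \cite{Asl} proved that every broad and free variety meets the graph of $j$, once $j$ is extended to $\C\minus\R$ by $j(-z)=j(z)$. The same paper shows that Conjecture~\ref{AK conj} itself is false. For large $R$ the system
\begin{equation}\label{counterexample}
z_1=z_3+\iu R,\qquad z_2=z_4+\iu R,\qquad j(z_1)j(z_2)=1
\end{equation}
has no solution in $\UH^4$. The problem on $\UH$ is left open in \cite[\S1.3]{Asl}. The positive result given there for $\UH$ requires the variety of inputs to be defined over $\R$, and it is suggested that general conditions might not even be semi-algebraic.

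We show that there is an algebro-geometric answer. An input which is confined to a half-plane may have very little room to move, so it should be counted as a constant by the equations for the other variables. We allow any set $A$ of the inputs to be confined.

\begin{defn}
Let $A\subs[n]$. Then $V$ is \emph{$A$-broad} if
\[\td(x_K,y_K/x_{A\minus K})\ge|K|\qquad\text{for all }K\subs[n].\]
We write $\Omega_A$ for the set of $z\in(\C\minus\R)^n$ with $z_k\in\UH$ for all $k\in A$, and $\G_A$ for the graph $\{(z,j(z))\mid z\in\Omega_A\}$.
\end{defn}

\begin{theorem}\label{main}
If $V$ is $A$-broad and input-free and meets $\Omega_A\times\C^n$, then $V\cap\G_A$ is Zariski dense in $V$.
\end{theorem}

The case $A=[n]$ is the corrected form of Conjecture~\ref{AK conj}. The case $A=\emptyset$ recovers Aslanyan's theorem, without the assumption on the outputs. The system~\eqref{counterexample} is not $[4]$-broad, as $K=\{1,2\}$ shows.

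The condition cannot be weakened. For $g\in\PGL_2(\C)^n$, let $gV$ be the closure in $\C^n\times\C^n$ of the image of $V$ under $(x,y)\mapsto(g_1x_1,\ldots,g_nx_n,y)$. Passing from $V$ to $gV$ does not change the dimension of any coordinate projection, so it preserves broadness, $A$-broadness and every other condition of that kind.

\begin{theorem}\label{converse}
If $V$ is not $A$-broad then, for all $g$ in some non-empty open subset of $\PGL_2(\C)^n$, the variety $gV$ meets $\UH^n\times\C^n$ but does not meet $\G_A$.
\end{theorem}

\begin{cor}\label{equivalence}
Let $V$ be free. The following are equivalent.
\begin{enumerate}
\item $V$ is $A$-broad.
\item Whenever $gV$ is free and meets $\Omega_A\times\C^n$, the set $gV\cap\G_A$ is Zariski dense in $gV$.
\item Whenever $gV$ is free and meets $\Omega_A\times\C^n$, the set $gV\cap\G_A$ is non-empty.
\end{enumerate}
\end{cor}

For an example in which the variety of inputs is not defined over $\R$, take
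\begin{align*}
j(z)+j(w)+j(z+\iu w)+j(zw)&=z,\\
j(z)+2j(w)+3j(z+\iu w)+4j(zw)&=w.
\end{align*}
Any two of the four inputs are algebraically independent, and any two outputs are independent over the inputs. So the variety is input-free and $[4]$-broad. All four inputs lie in $\UH$ when $z=w=1+\iu$. Hence there is a Zariski-dense set of solutions with all four inputs in $\UH$.

The method comes from Kirby's work on blurred exponentiation \cite[Proposition~6.2]{Kir}, which was carried over to blurrings of $j$ in \cite{AK}. One moves the graph by a group, shows that an open set of group elements gives a solution, and concludes that any dense set of group elements contains one which does. Here the group is a power of $\PSL_2(\R)$. The dense set consists of products of modular transformations, which $j$ does not see, with the elements of a horocycle, which only reparametrise $V$ near a real point. So the solutions obtained are exact.

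This way of producing a dense set, by Ratner's theorem and a second-order M\"obius approximation, is due to Aslanyan \cite[\S1.5]{Asl}, who built on \cite{Gal}. The use of a triangular system, with its inputs divided according to whether they approach real or non-real values, also follows \cite{Asl}. The main new ingredient is Proposition~\ref{boundary}. It shows that any variety meeting a power of $\UH$, real or not, has a boundary point where a whole transcendence basis is real, and which can be approached from inside along a straight line in those coordinates. The approximation is then carried out along that line, and this controls the half-planes. We have no control over which basis becomes real, and $A$-broadness is what makes every basis usable.

\subsection*{Overview}
Section~\ref{j section} recalls the Ax--Schanuel theorem. Section~\ref{broad section} puts an $A$-broad variety in triangular form. The boundary point is found in Section~\ref{boundary section}, and Section~\ref{chart section} parametrises $V$ near it. Section~\ref{density section} contains the density argument. The main theorems are proved in Section~\ref{proofs section}, and Section~\ref{remarks section} discusses their scope.

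\section{The $j$-function}\label{j section}

We write $G=\PSL_2(\R)$ and $\Gamma=\PSL_2(\Z)$. The function $j:\UH\to\C$ is $\Gamma$-invariant and surjective, and it is a local biholomorphism except where its value is $0$ or $1728$.

We call a finite family of holomorphic functions on a connected open set \emph{unrelated} if none is constant and no identity $f_k=gf_l$ holds with $k\ne l$ and $g\in\PGL_2(\Q)$.

\begin{fact}[Ax--Schanuel for $j$, {\cite[Theorem~1.3]{PT}}]\label{AS}
Let $U\subs\C^N$ be open and connected, and let $f_1,\ldots,f_m:U\to\UH$ be unrelated holomorphic functions whose Jacobian matrix has generic rank $r$. Then $\td(f,j(f))\ge m+r$.
\end{fact}

The statement in \cite{PT} includes $j'(f)$ and $j''(f)$ and has the bound $3m+r$. We have discarded those $2m$ functions.

\begin{cor}\label{AS cor}
Let $f_1,\ldots,f_m:U\to\C\minus\R$ be unrelated, and let $t_1,\ldots,t_N$ be the coordinates on $U$. Then $\td(t,f,j(f))\ge N+m$.
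\end{cor}
\begin{proof}
After changing signs, Fact~\ref{AS} applies. The differentials of the elements of $\C(f,j(f))$ span a space of dimension $r$ over the meromorphic functions on $U$. Choose $N-r$ of the coordinates whose differentials are independent modulo this space. They are algebraically independent over $\C(f,j(f))$.
\end{proof}

\section{Broadness and triangular systems}\label{broad section}

In characteristic zero, elements of a field extension are algebraically independent if and only if their K\"ahler differentials are linearly independent. So we can use the following theorem.

\begin{fact}[Rado, \cite{Rado}]\label{Rado}
Let $S_1,\ldots,S_m$ be finite subsets of a vector space. Suppose that, for each $k$, the union of any $k$ of them spans a space of dimension at least $k$. Then there are linearly independent vectors $e_1\in S_1,\ldots,e_m\in S_m$.
\end{fact}

\begin{lemma}\label{triangular}
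Let $V$ be $A$-broad, and let $I_0\subs A$ be such that $x_{I_0}$ is algebraically independent. Then there are a partition $[n]=I\sqcup J$ with $I_0\subs I$, and a linear order $\prec$ on $J$, such that
\begin{enumerate}
\item the tuple $(x_I,y_J)$ is algebraically independent, and
\item for each $l\in J$, the input $x_l$ is algebraic over $\C(x_I,(y_m)_{m\prec l})$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $K\subs[n]\minus I_0$ then $I_0\subs A\minus K$, so
\[\td(x_K,y_K/x_{I_0})\ge\td(x_K,y_K/x_{A\minus K})\ge|K|.\]
Apply Fact~\ref{Rado} to the sets $\{dx_k,dy_k\}$ for $k\notin I_0$, with differentials taken over $\C(x_{I_0})$. This gives a partition with $I_0\subs I$ satisfying (1). Choose one with $|I|$ maximal.

Now take differentials over $\C(x_I)$. The $dy_l$ for $l\in J$ are independent. By maximality, for every non-empty $S\subs J$ the family $(dx_S,dy_{J\minus S})$ is dependent. Taking $S=\{l\}$, we can write $dx_l=\sum_{m\in J}a_{lm}\,dy_m$ with $a_{ll}=0$. Draw an arrow from $m$ to $l$ when $a_{lm}\ne0$.

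Suppose there is a directed cycle, and let $S$ be the set of vertices of a shortest one. The only arrows within $S$ are those of the cycle. So $(a_{lm})_{l,m\in S}$ has exactly one non-zero entry in each row and column, and is invertible. Then $(dx_S,dy_{J\minus S})$ is independent, a contradiction. So there is a linear order on $J$ in which every arrow goes upwards, and this order satisfies (2).
\end{proof}

\section{Real boundary points}\label{boundary section}

The first half of the next proof is the classical argument which locates the Shilov boundary of an analytic polyhedron. The Shilov boundary of the symmetric domain itself was used for existential closedness in \cite{EZ}.

\begin{prop}\label{boundary}
Let $A$ be a non-empty finite set, and let $X\subs\C^A$ be an irreducible variety which meets $\UH^A$ and has no constant coordinate. Then there are sets $I_0\subs K_0\subs A$ with $|I_0|=\dim X$, a polydisc $U_0\subs\C^{I_0}$ with real centre, a holomorphic map $F:U_0\to X$ and a vector $v\in\R^{I_0}$ such that
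\begin{enumerate}
\item $F_i(s)=s_i$ for $i\in I_0$,
\item $F_l(U_0)\subs\UH$ for $l\in A\minus K_0$,
\item $F_k(s)$ is real for $k\in K_0$ and real $s\in U_0$, and
\item $dF_k(s)v>0$ for $k\in K_0$ and real $s\in U_0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $d=\dim X$, and call $I\subs A$ a \emph{basis} if $x_I$ is a transcendence basis of $\C(X)$. For a basis $I$ and $k\notin I$, the ideal of relations among $x_I,x_k$ is generated by one irreducible polynomial $Q_{I,k}$. Scale it so that one of its coefficients is $1$. It does not divide $\partial Q_{I,k}/\partial x_k$, and it divides the polynomial $\overline Q_{I,k}$ with conjugate coefficients only if it is real. So there is a non-empty smooth Zariski-open subset $X^o$ of $X$ with the following properties.
\begin{itemize}
\item[(a)] For each $K\subs A$, the map $x_K$ has rank $\td(x_K)$ at every point of $X^o$.
\item[(b)] No $\partial Q_{I,k}/\partial x_k$ has a zero on $X^o$.
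\item[(c)] If $Q_{I,k}$ is not real then $\overline Q_{I,k}$ has no zero on $X^o$.
\end{itemize}

\emph{Choice of the point.} Change to the coordinates $\xi_k=(x_k-\iu)/(x_k+\iu)$, in which $\UH^A$ is the unit polydisc. Let $X'\subs\C^A$ be the closed variety corresponding to $X$, and let $P$ be its intersection with the open unit polydisc. Choose a polynomial $p(\xi)$, not identically zero on $X'$, such that every point of $X'$ where $p\ne0$ corresponds to a point of $X^o$. Since $P$ is non-empty and open in $X'$, the maximum of $|p|$ on the compact set $\overline P$ is positive. Among the points where it is attained, choose one with $\sum_k|\xi_k|^2$ as large as possible. It corresponds to a point $a\in X^o$ in the closure of $X\cap\UH^A$. Let $K_0=\{k\mid a_k\in\R\}$, so that $a_l\in\UH$ for $l\notin K_0$.

We claim that $\td(x_{K_0})=d$. By (a) and the constant rank theorem, $a$ has a neighbourhood in $X$ of the form $B'\times B''$, where $x_{K_0}$ depends only on the first factor and $B''$ is a ball of dimension $d-\td(x_{K_0})$. Take it so small that $x_l\in\UH$ on it for all $l\notin K_0$. Its intersection with $\UH^A$ then has the form $P'\times B''$. Writing $a=(a',a'')$, we see that all of $\{a'\}\times B''$ lies in the closure of $X\cap\UH^A$. By the maximum principle $p$ is constant on this ball. So the Euclidean norm of $\xi$ on the ball has a maximum at the interior point $a$, and hence $\xi$ is constant on it. Thus $B''$ is a point, which proves the claim.

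Choose a basis $I_0\subs K_0$. By (a), the map $x_{I_0}$ has a local inverse $F$ on a small polydisc $U_0$ centred at the real point $s_0=a_{I_0}$, with $F(s_0)=a$ and $F(U_0)\subs X^o$. Conditions (1) and (2) hold if $U_0$ is small.

\emph{Condition (3).} Let $k\in K_0\minus I_0$ and $Q=Q_{I_0,k}$. The point $(s_0,a_k)$ is a real zero of $Q$, so it is a zero of $\overline Q$. By (c), $Q$ is real. By (b), for $s$ near $s_0$ the number $F_k(s)$ is the only root of $Q(s,\cdot)$ near $a_k$. For real $s$ its conjugate is also such a root, so $F_k(s)$ is real.

\emph{Condition (4).} The linear forms $dF_k(s_0)$ for $k\in K_0$ are real, and by (a) none is zero. It is enough to find a real vector $v$ on which they are all positive, and then to shrink $U_0$. Suppose there is none. Then $0$ is in their convex hull, so there is a relation
\[\sum_{k\in C}c_k\,dF_k(s_0)=0\qquad\text{with }\emptyset\ne C\subs K_0\text{ and all }c_k>0.\]
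Take $C$ minimal. The forms indexed by any proper subset of $C$ are then linearly independent, since otherwise subtracting a suitable multiple of a relation among them would give a smaller $C$. Pick $l\in C$ and put $C'=C\minus\{l\}$, which is non-empty.

By (a), both $F_{C'}$ and $F_C$ have constant rank $|C'|$. So $F_l=\Phi(F_{C'})$ near $s_0$, for a holomorphic function $\Phi$ on a polydisc centred at $a_{C'}$. Since $F_{C'}$ restricts to a submersion on real points, $\Phi$ is real at real points. We have $\partial_k\Phi(a_{C'})=-c_k/c_l$, so we may assume that $\re\partial_k\Phi<0$ on the polydisc for all $k\in C'$. If $\alpha+\iu\beta$ lies in the polydisc, with $\alpha$ real and all $\beta_k>0$, then
\[\im\Phi(\alpha+\iu\beta)=\int_0^1\sum_{k\in C'}\beta_k\,\re\partial_k\Phi(\alpha+\iu t\beta)\,dt<0.\]
So no point of $X$ near $a$ lies in $\UH^A$. This contradicts the choice of $a$.
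\end{proof}

\section{A local parametrisation}\label{chart section}

We now extend the parametrisation to all the coordinates of $V$. In doing so we solve the equations $y_l=j(x_l)$ for those inputs which stay away from the real line.

\begin{prop}\label{chart}
Let $V$ satisfy the hypotheses of Theorem~\ref{main}, and let $Z$ be a proper Zariski-closed subset of $V$. Then there are a partition $[n]=I\sqcup M\sqcup L$, a polydisc $U\subs\C^I$ with real centre, a polydisc $U'\subs\C^M$, a vector $v\in\R^I$ and a holomorphic map
\[\phi=(f_1,\ldots,f_n,h_1,\ldots,h_n):U\times U'\to V\minus Z\]
with the following properties, where $(s,w)$ are the coordinates on $U\times U'$ and $K=I\cup M$.
\begin{enumerate}
\item $f_i=s_i$ for $i\in I$, and $h_m=w_m$ for $m\in M$.
\item For $l\in L$, the function $f_l$ takes values in $\C\minus\R$, and in $\UH$ if $l\in A$. Moreover $h_l=j(f_l)$.
\item The $f_k$ for $k\in K$ depend only on $s$, are real for real $s$, and are unrelated.
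\item $df_k(s)v>0$ for $k\in K\cap A$ and real $s\in U$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Proposition~\ref{boundary} to the Zariski closure of $x_A(V)$, to get $I_0$, $K_0$, $F$ and $v$. If $A$ is empty, take these to be empty. Note that $x_{I_0}$ is a transcendence basis of $\C(x_A)$. Take $I$, $J$ and $\prec$ from Lemma~\ref{triangular}, and extend $v$ by zeros to a vector in $\R^I$. Then $I\cap A=I_0$.

We build an embedding $\iota$ over $\C$ of larger and larger subfields $E$ of $\C(V)$ into the meromorphic functions on a polydisc in $\C^I\times\C^M$, where the set $M$ also grows. Call a point $(s,w)$ \emph{half-real} if $s$ is real. The polydisc will always have a half-real centre, and to \emph{shrink} it is to replace it by a smaller such polydisc, possibly with another centre.

A holomorphic function which vanishes at all half-real points is zero. So after shrinking we can assume that the images of finitely many given non-zero elements of $E$ are holomorphic and have no zeros. If $\alpha$ is algebraic over $E$, apply this to the non-zero coefficients and the discriminant of its minimal polynomial. The image of that polynomial then has a holomorphic root, so $\iota$ extends to $E(\alpha)$.

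Start with $E=\C(x_A,x_I)$ and $M=L=\emptyset$. Put $\iota(x_I)=s$ and $\iota(x_A)=F(s_{I_0})$. This defines an embedding, because the image of $F$ is Zariski dense and $x_{I\minus I_0}$ is algebraically independent over $\C(x_A)$.

Now take the elements $l$ of $J$ in the order $\prec$. At this stage $E$ is a finite extension of $\C(x_I,(y_m)_{m\prec l})$, and $M\sqcup L=\{m\mid m\prec l\}$. By Lemma~\ref{triangular}, $x_l$ is algebraic over $E$. Adjoin it to $E$ and extend $\iota$, so that $f_l=\iota(x_l)$ is holomorphic. The output $y_l$ is transcendental over $E$. To define $\iota(y_l)$ we distinguish two cases.

\emph{Case 1: $f_l$ is real at every half-real point.} For real $s$ the holomorphic function $f_l(s,\cdot)$ is real-valued, so constant. The derivatives $\partial f_l/\partial w_m$ therefore vanish at all half-real points, and $f_l$ depends only on $s$. Add $l$ to $M$, with a new variable $w_l$, and put $\iota(y_l)=w_l$.

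\emph{Case 2: $f_l$ is not real at some half-real point.} Shrink so that $f_l$ takes no real value. Since $V$ is input-free and $\iota$ is injective, the $f_m$ for $m\in L\cup\{l\}$ are unrelated. By Corollary~\ref{AS cor},
\[\td(s,w,f_L,j(f_L),f_l,j(f_l))\ge|I|+|M|+|L|+1.\]
All these functions other than $j(f_l)$ lie in $\iota(E)$, which has transcendence degree $|I|+|M|+|L|$. So $j(f_l)$ is transcendental over $\iota(E)$. Add $l$ to $L$ and put $\iota(y_l)=j(f_l)$.

When $J$ is exhausted, only the generators $y_i$ for $i\in I$ remain. Adjoin them one at a time, introducing an auxiliary complex variable for each one which is transcendental. Choose a polynomial which vanishes on $Z$ but not on $V$. Shrink so that the images of all $2n$ coordinates are holomorphic and the image of this polynomial has no zeros. Then fix values of the auxiliary variables, on which no input depends. This gives $\phi$, and (1) and (3) hold by construction. An index $l\in A\minus I_0$ falls under Case~1 if $l\in K_0$. Otherwise it falls under Case~2, and $f_l$ takes values in $\UH$. So $K\cap A=K_0$, and (2) and (4) hold as well.
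\end{proof}

\section{Solving the equations by density}\label{density section}

Let $u(T)\in G$ be the translation $z\mapsto z+T$.

\begin{fact}[Ratner, \cite{Rat}]\label{Ratner}
Let $\Lambda$ be a lattice in $G^r$, and let $N$ be a unipotent one-parameter subgroup of $G^r$. Then the closure of $\Lambda N$ is $\Lambda H$, for a closed connected subgroup $H\supseteq N$ such that $\Lambda\cap H$ is a lattice in $H$.
\end{fact}

The next lemma is a standard consequence.

\begin{lemma}\label{dense}
Let $m_1,\ldots,m_r\in G$. Suppose that the points $m_k(\infty)$ are real irrational numbers in distinct $\PGL_2(\Q)$-orbits. Then for every $T_0$ the set
\[\{(\gamma_1m_1u(T),\ldots,\gamma_rm_ru(T))\mid\gamma_1,\ldots,\gamma_r\in\Gamma,\ T\in\R,\ |T|>T_0\}\]
is dense in $G^r$.
\end{lemma}
\begin{proof}
The corresponding set with $|T|\le T_0$ is closed and has empty interior, so we may ignore the restriction on $T$. Apply Fact~\ref{Ratner} to $\Lambda=\Gamma^r$ and $N=\{(m_ku(T)m_k^{-1})_k\mid T\in\R\}$. We must show that $H=G^r$. If the image $H'$ of $H$ under a projection to $G^e$ is closed, then $\Gamma^e\cap H'$ is a lattice in $H'$, because the finite invariant measure can be pushed forward.

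The projection of $H$ to the $k$th factor is a connected Lie subgroup containing the unipotent group which fixes $m_k(\infty)$. So it is that unipotent group, or the stabiliser of $m_k(\infty)$, or $G$. The first meets $\Gamma$ trivially, since $m_k(\infty)$ is irrational. The second is not unimodular, so has no lattice. Hence $H$ projects onto each factor.

Suppose $H\ne G^r$. Since $\mathfrak{sl}_2(\R)$ is simple, Goursat's lemma gives $k\ne l$ such that the projection of $H$ to the factors $k$ and $l$ is the graph of an automorphism $g\mapsto hgh^{-1}$, with $h\in\PGL_2(\R)$. Then $\Gamma\cap h^{-1}\Gamma h$ is a lattice in $G$. So $h$ is in the commensurator of $\Gamma$, which is $\PGL_2(\Q)$. Since $N\subs H$ we also have $hm_k(\infty)=m_l(\infty)$, a contradiction.
\end{proof}

The following is a variant of the modular approximation theorem of \cite[\S1.5]{Asl}. Here all the variables tend to the real point at the same rate, and the transformations preserve $\UH$.

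\begin{lemma}\label{zoom}
Let $f_1,\ldots,f_r$ be holomorphic near $s_0\in\R^d$ and real at real points. Suppose that the $f_k(s_0)$ are irrational and in distinct $\PGL_2(\Q)$-orbits. Let $v\in\R^d$ be such that each $b_k=df_k(s_0)v$ is positive, and put
\[\lambda_k=df_k(s_0)/b_k,\qquad s_T(\zeta)=s_0-\frac vT+\frac{\zeta}{T^2}\quad(\zeta\in\C^d).\]
Then for every $g\in G^r$ there are real $T_\nu$ with $|T_\nu|\to\infty$, and $\gamma_{k,\nu}\in\Gamma$, such that for each $k$
\[\gamma_{k,\nu}f_k(s_{T_\nu}(\zeta))\to g_k\lambda_k(\zeta)\]
uniformly for $\zeta$ in a neighbourhood of $\iu v$.
\end{lemma}
\begin{proof}
Let $a_k=f_k(s_0)$, and let $q_k\in\R$ be the quadratic term of the Taylor series of $f_k$ at $s_0$, evaluated at $v$. Uniformly for bounded $\zeta$,
\[f_k(s_T(\zeta))=a_k-\frac{b_k}{T}+\frac{b_k\lambda_k(\zeta)+q_k}{T^2}+O(|T|^{-3}).\]
Let $m_k$ be the M\"obius transformation with
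\[m_k^{-1}(z)=\frac{b_k}{a_k-z}-\frac{q_k}{b_k}.\]
It lies in $G$ because $b_k>0$, and $m_k(\infty)=a_k$. Substituting the expansion gives $m_k^{-1}f_k(s_T(\zeta))=T+\lambda_k(\zeta)+O(|T|^{-1})$, that is,
\[f_k(s_T(\zeta))=m_ku(T)\bigl(\lambda_k(\zeta)+O(|T|^{-1})\bigr).\]
By Lemma~\ref{dense} we can arrange that $\gamma_{k,\nu}m_ku(T_\nu)\to g_k$ for all $k$. Since $\lambda_k(\iu v)=\iu$, the arguments stay in a compact subset of $\UH$ for $\zeta$ near $\iu v$ and $\nu$ large. The result follows.
\end{proof}

\begin{prop}\label{solve}
Let $\phi$ be as in Proposition~\ref{chart}. Suppose that each $h_k$ either is constant or omits the values $0$ and $1728$. Then the image of $\phi$ meets $\G_A$.
\end{prop}
\begin{proof}
The real zeros of a non-zero holomorphic function on $U$ are nowhere dense in $U\cap\R^I$. So by condition (3) and the Baire category theorem there is a real $s_0\in U$ such that the $f_k(s_0)$ for $k\in K$ are irrational and in distinct $\PGL_2(\Q)$-orbits, and none of the $df_k(s_0)$ is zero. Move $v$ slightly so that $df_k(s_0)v\ne0$ for all $k\in K$, keeping condition (4) at $s_0$. Let $\epsilon_k$ be the sign of $df_k(s_0)v$, so $\epsilon_k=1$ for $k\in K\cap A$. Lemma~\ref{zoom} applies to the functions $\epsilon_kf_k$, and we use its notation. For $i\in I$ we have $\lambda_i(\zeta)=\zeta_i/v_i$.

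Fix $w_0\in U'$. By the hypothesis on the $h_k$, near $(s_0,w_0)$ there are holomorphic functions $\tau_k(s,w)$ with values in $\UH$ such that $j(\tau_k)=h_k$ for $k\in K$. For $m\in M$, the function $\tau_m$ depends only on $w_m$ and has non-zero derivative.

We first solve the limiting equations, blurred by $G$. For $g\in G^K$ define a map from a neighbourhood of $(\iu v,w_0)$ in $\C^I\times\C^M$ to $\C^K$ by
\[\theta_g(\zeta,w)=\bigl(g_k\lambda_k(\zeta)-\tau_k(s_0,w)\bigr)_{k\in K}.\]
It vanishes at $(\iu v,w_0)$ provided that $g_k(\iu)=\tau_k(s_0,w_0)$ for all $k$. This determines each $g_k$ up to a rotation about $\iu$, so the derivative $c_k=g_k'(\iu)$ can be any point of a certain circle centred at $0$.

The Jacobian matrix of $\theta_g$ at $(\iu v,w_0)$ has rows $\bigl(c_k\lambda_k,\,-\partial_w\tau_k(s_0,w_0)\bigr)$. Its determinant is a polynomial in the $c_k$. If we substitute $c_k=1$ for $k\in I$ and $c_k=0$ for $k\in M$, the matrix becomes block triangular, and both diagonal blocks are invertible diagonal matrices. So the polynomial is not zero. A product of circles is Zariski dense in $\C^K$, so we can choose $g$ such that $\theta_g$ is a local biholomorphism at its zero $(\iu v,w_0)$.

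Now we remove the blurring. Take $T_\nu$ and $\gamma_{k,\nu}$ from Lemma~\ref{zoom} for this $g$, and put
\[\theta_\nu(\zeta,w)=\Bigl(\gamma_{k,\nu}\bigl(\epsilon_kf_k(s_{T_\nu}(\zeta))\bigr)-\tau_k(s_{T_\nu}(\zeta),w)\Bigr)_{k\in K}.\]
These holomorphic maps converge to $\theta_g$ uniformly near $(\iu v,w_0)$. By Rouch\'e's theorem in several variables, $\theta_\nu$ has a zero $(\zeta,w)$ there when $\nu$ is large. Let $s=s_{T_\nu}(\zeta)$. For $k\in K$, the number $\epsilon_kf_k(s)$ lies in the $\Gamma$-orbit of $\tau_k(s,w)\in\UH$. So $f_k(s)$ is not real, it lies in $\UH$ if $k\in A$, and $j(f_k(s))=h_k(s,w)$. Condition (2) gives the same conclusions for the indices in $L$. Hence $\phi(s,w)\in\G_A$.
\end{proof}

\section{Proofs of the main theorems}\label{proofs section}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Z$ be a proper Zariski-closed subset of $V$. Enlarge it to contain the points where some non-constant output takes the value $0$ or $1728$. Proposition~\ref{chart} gives a map $\phi$ into $V\minus Z$, and by Proposition~\ref{solve} its image meets $\G_A$. So $V\cap\G_A$ is not contained in $Z$.
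\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse}]
Take $K$ such that $\td(x_K,y_K/x_B)<|K|$, where $B=A\minus K$. Let $W$ be the closure in $\C^B\times(\PP^1\times\PP^1)^K$ of the image of $V$ under $(x_B,x_K,y_K)$. By the fibre dimension theorem there is a point of $V$, with inputs $a=(a_1,\ldots,a_n)$, such that the fibre $W_0$ of $W$ over $a_B$ has dimension less than $|K|$.

For each $k\in K$ in turn, intersect $W_0$ with a set $\{x_k=c_k\}\cup\{y_k=b_k\}$. Here $b_k,c_k\in\C$ are chosen so that $c_k\ne a_k$ and so that this set contains no irreducible component of what is left of $W_0$. Each step lowers the dimension, so the final intersection is empty. By compactness of $\PP^1$, there is $\delta>0$ such that no point of $W$ satisfies both
\begin{equation}\label{near}
\begin{aligned}
&|x_k-a_k|<\delta&&\text{for all }k\in B,\\
&|x_k-c_k|<\delta\ \text{ or }\ |y_k-b_k|<\delta&&\text{for all }k\in K.
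\end{aligned}
\end{equation}
We may assume that $\delta<|a_k-c_k|$ for $k\in K$. Consider the following conditions on $g\in\PGL_2(\C)^n$.
\begin{itemize}
\item[(i)] $g_ka_k\in\UH$ for all $k\in[n]$.
\item[(ii)] For $k\in B$, the closure of $g_k^{-1}\UH$ in $\PP^1$ lies in the disc $|x-a_k|<\delta$.
\item[(iii)] For $k\in K$, the map $g_k$ sends the compact set $\{|x-c_k|\ge\delta\}\cup\{\infty\}$ into the open set $\{z\in\UH\mid|j(z)-b_k|<\delta\}$.
\end{itemize}
These conditions are open, and they can be satisfied. For $k\in B$, map the disc $|x-a_k|<\delta/2$ onto $\UH$. For $k\in K$, take $g_kx=\tau_k+\eta/(x-c_k)$, where $\tau_k\in\UH$ satisfies $j(\tau_k)=b_k$ and $\eta\ne0$ is small. For the other $k$ only (i) is required.

Let $g$ satisfy the conditions. By (i), $gV$ meets $\UH^n\times\C^n$. Suppose that $(z,y)\in gV\cap\G_A$, and put $x_k=g_k^{-1}z_k\in\PP^1$. Since $B\subs A$, condition (ii) gives the first line of \eqref{near}, and $(x_B,x_K,y_K)$ is a point of $W$. Since $y_k=j(g_kx_k)$, condition (iii) gives the second line. This contradicts the choice of $\delta$.
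\end{proof}

\begin{proof}[Proof of Corollary~\ref{equivalence}]
If $V$ is $A$-broad then so is $gV$, so (1) implies (2) by Theorem~\ref{main}. Clearly (2) implies (3).

Suppose (1) fails. The inputs are non-constant, so for each pair $k\ne l$ there is at most one $\mu\in\PGL_2(\C)$ with $x_k=\mu x_l$ on $V$. The variety $gV$ is free unless $g_k\mu g_l^{-1}\in\PGL_2(\Q)$ for some such $k$, $l$ and $\mu$. This excludes only a meagre set of $g$. So $gV$ is free for some $g$ in the open set of Theorem~\ref{converse}, and (3) fails.
\end{proof}

\section{Final remarks}\label{remarks section}

Zariski density of the solutions in $\UH^n$ is the hypothesis of Eterovi\'c's theorems on generic solutions \cite[Theorems~1.1 and~1.2]{Ete}. Let $V$ be free and $[n]$-broad, and suppose it meets $\UH^n\times\C^n$. Assume the modular Schanuel conjecture with derivatives and the modular Zilber--Pink conjecture. Then for every finitely generated field of definition, $V$ has a point $(z,j(z))$ with $z\in\UH^n$ which is generic over that field. The two conjectures are not needed if $V$ has no $C_j$-factors in the sense of \cite{Ete}. This is so, for example, when $\td(x_K,y_K)>|K|$ for all non-empty $K$.

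\medskip

Corollary~\ref{equivalence} is a statement about the whole family of varieties $gV$. An individual variety can have solutions in $\UH^n$ without being $[n]$-broad, and we do not characterise when this happens. No semi-algebraic condition on the coefficients can do so. Indeed, the set $\Sigma$ of fixed points of $j$ in $\UH$ is discrete, and it is infinite by Theorem~\ref{main}. For $a\in\UH$ and $r>0$ consider the broad and free variety in $\C^2\times\C^2$ given by
\[y_1=x_1,\qquad (r-x_1+a)\,x_2=\iu\,(r+x_1-a).\]
Here $x_2\in\UH$ exactly when $|x_1-a|<r$. So there is a solution in $\UH^2$ exactly when that disc meets $\Sigma$. If the set of such $(a,r)$ were semi-algebraic, then so would be the set of $a$ for which every $r>0$ has this property. That set is $\Sigma$.

\medskip

Aslanyan and Kirby also stated a conjecture for $j$ together with its derivatives \cite[Conjecture~1.6]{AK}. The results above suggest the following form of it on $\UH$.

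\begin{conj}
Let $V\subs\C^{4n}$ be irreducible, with non-constant coordinates $(x,y,y',y'')$. Suppose that $V$ meets $\UH^n\times\C^{3n}$, that the closure of its projection to $(x,y)$ is free, and that
\[\td(x_K,y_K,y'_K,y''_K/x_{[n]\minus K})\ge3|K|\qquad\text{for all }K\subs[n].\]
Then $(z,j(z),j'(z),j''(z))\in V$ for some $z\in\UH^n$.
\end{conj}

The case $n=1$ is proved in \cite{AEM}. Our argument does not prove the general case, because $j'$ and $j''$ are not $\Gamma$-invariant and the equations need not converge along the sequence in Lemma~\ref{zoom}.

\end{document}
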